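\documentclass{amsart}

\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Cells}{\mathcal{K}}
\newcommand{\Cantor}{\mathfrak{C}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\epsilon}{\varepsilon}

\title[Coarse non-embeddability in $V$]
{Groups of homeomorphisms of the line that do not coarsely embed in Thompson's group $V$}
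\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Stein group $F_{2,3}$ and the Lodha--Moore group do not coarsely embed in Thompson's group $V$, and hence do not coarsely embed in $F$ or $T$.
In fact they admit no Lipschitz map to $V$ with fibres of bounded size.
The same holds for every Brown--Stein--Thompson group with non cyclic slope group, and for a finitely generated subgroup of every Bieri--Strebel group whose slope group has rank greater than one.
This turns non-embeddability theorems of Lodha, Hyde--Moore and Hyde--Skipper--Zaremsky for these groups into statements about their Cayley graphs.
The obstruction is a new inequality satisfied by every group that coarsely embeds in $V$.
It bounds from below the cost of switching commuting elements along the lines of a high dimensional grid, and its proof combines hypercontractivity with a coding argument.
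\end{abstract}

\maketitle

\section{Introduction}

A map between finitely generated groups is called \emph{regular} \cite{BST} if:
\begin{enumerate}
\item It is Lipschitz with respect to word metrics.
\item There is a finite upper bound on the cardinalities of its fibres.
\end{enumerate}
Injective homomorphisms, quasi-isometric embeddings and coarse embeddings are all regular, and so are compositions of regular maps.
Let $\NN$ be the class of groups that contain a finitely generated subgroup with no regular map to Thompson's group $V$.
This class is closed under passing to overgroups.
A finitely generated group in $\NN$ does not coarsely embed in $F$, $T$ or $V$, and is not quasi-isometric to any finitely generated subgroup of $V$.

Our method for placing a group in $\NN$ is to find in it configurations of the following kind.
Write $[k]$ for a set with $k$ elements.
A \emph{line} in $[k]^d$ is a set of $k$ points obtained by fixing all coordinates but one.

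\begin{defn}\label{griddef}
Let $H$ be a group with a fixed finite generating set.
A \emph{$(d,k,L)$-grid} in $H$ is a family of commuting elements $b_w$, $w\in [k]^d$, such that:
\begin{enumerate}
\item The products $b_S=\prod_{w\in S}b_w$, for $S\subseteq [k]^d$, are pairwise distinct.
\item If $S$ is contained in a line, then $b_S$ has word length at most $Lk$.
\end{enumerate}
\end{defn}

One may think of the $b_w$ as lamps, which can be switched a line at a time, in any of $d$ directions, at a cost of $L$ per lamp.
We show that in $V$ this cost must grow almost linearly with the number of directions.

\begin{thm}\label{obstruction}
Let $H$ be a finitely generated group that admits a regular map to $V$.
Then there is a constant $C$ such that every $(d,k,L)$-grid in $H$ with $L\geq 2$ and $2\leq k\leq 2^d$ satisfies
$$d\leq C\,L\log L.$$
\end{thm}

This is sharp up to the logarithm (Remark \ref{sharp}).

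The applications concern a problem that has so far been studied for homomorphisms: which relatives of Thompson's groups embed in them?
Using his theory of coherent actions, Lodha \cite{Lodha} proved that two families of groups do not embed in $F$.
The first consists of the Brown--Stein--Thompson groups and Bieri--Strebel groups whose slope group has rank greater than one.
The second consists of the coherent groups with a nonamenable orbit equivalence relation, such as the groups of Monod \cite{Monod} and Lodha--Moore \cite{LodhaMoore}.
Hyde and Moore \cite{HydeMoore} found another obstruction, based on rotation numbers.
Recently Hyde, Skipper and Zaremsky \cite{HSZ} showed that $F_{2,3}$ does not embed even in $V$.
The Lodha--Moore group does not embed in $V$ because it has a distorted cyclic subgroup (see \cite{BCR}).

These arguments analyse the dynamics of a homomorphic image, and they give no information about maps that are not homomorphisms.
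Such maps are plentiful.
For instance, $F$ has no non abelian free subgroup, but it has a free subsemigroup and contains $F\times F$, so every finite product of trees of bounded degree maps regularly to $F$.
Nor can growth or asymptotic dimension serve as obstructions, since $F$ has exponential growth and contains $\Z^n$ for all $n$.
This leaves the following question.

\begin{question}\label{Q}
Do the groups in the two families above coarsely embed in $F$, or at least in $V$?
\end{question}

For the first family the answer is always negative, for a reason that is visible near a single point.

\begin{thm}\label{main1}
Let $G<\Homeo^+(\R)$ and $x\in \R$. For $\nu>0$ put $\delta_\nu(y)=x+\nu(y-x)$. Assume that:
\begin{enumerate}
\item The group of those $\nu$ for which some element of $G$ agrees with $\delta_\nu$ near $x$ has rank greater than one.
\item For some $\nu\neq 1$ there are $\alpha,\beta\in G$ such that $\alpha$ is the identity on $(-\infty,x]$ and agrees with $\delta_\nu$ on a right neighbourhood of $x$, while $\beta$ is the identity on $[x,\infty)$ and agrees with $\delta_\nu$ on a left neighbourhood of $x$.
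\item There is a neighbourhood $J$ of $x$ such that, for arbitrarily small $t>0$, some element of $G$ agrees with $y\mapsto y+t$ on $J$.
\end{enumerate}
Then $G\in \NN$.
\end{thm}

\begin{cor}\label{cor1}
If $P$ has rank greater than one, then the Bieri--Strebel group $G(I;A,P)$ lies in $\NN$.
\end{cor}

For integral slopes this gives a complete answer.

\begin{cor}\label{cor2}
Let $n_1,\dots,n_r\geq 2$ be integers and let $G=F(n_1,\dots,n_r)$ be the associated Brown--Stein--Thompson group. The following are equivalent:
\begin{enumerate}
\item $G$ is isomorphic to a subgroup of $F$.
\item $G$ coarsely embeds in $V$.
\item $G$ admits a regular map to $V$.
\item The slope group $\langle n_1,\dots,n_r\rangle$ is cyclic.
\end{enumerate}
In particular, $F_{2,3}=F(2,3)$ does not coarsely embed in $V$.
\end{cor}

The principal examples in the second family all contain one of the following two generator groups.
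For $\mu>1$ and $p\in \R$, let $f_p$ be the homeomorphism that is the identity on $(-\infty,p]$ and equals $y\mapsto p+\mu(y-p)$ on $[p,\infty)$. Put $B_\mu=\langle f_0,f_1\rangle$.

\begin{thm}\label{main2}
For every $\mu>1$, the group $B_\mu$ admits no regular map to $V$.
\end{thm}

\begin{cor}\label{cor3}
The following groups lie in $\NN$:
\begin{enumerate}
\item The Lodha--Moore group.
\item Monod's group $H(A)$, for any subring $A<\R$ with a unit other than $\pm1$, for example $\Z[\sqrt2]$ or $\Z[\frac12]$.
\item The broken Baumslag--Solitar groups $G_\lambda$, $\lambda\neq 1$.
\item The Bieri--Strebel groups $G(I;A,P)$ with $I$ unbounded and $P$ nontrivial.
\end{enumerate}
\end{cor}

The method is not confined to dimension one.

\begin{thm}\label{main3}
For $n\geq 2$, the Brin--Thompson group $nV$ admits no regular map to $V$.
\end{thm}

Here is an outline.
In the groups of Theorems \ref{main1} and \ref{main2}, a short word can translate a whole interval by an extremely small amount.
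A row of large bumps can therefore be positioned with great accuracy at almost no extra cost, and one commutator turns it into a row of tiny lamps.
This produces grids in which $L$ is polynomial in $\log d$.
On the other side, an element of $V$ is a linked structure of ``cells'', and a generator alters only boundedly many of them.
Suppose that a random state of a grid is stored in such a structure.
A cell that occurs with probability $2^{-h}$ must be sensitive to about $h$ lines, as long as $h\leq 2^d$.
A coding argument shows that each of many disjoint ranges of $h$ contains cells that together carry a definite fraction of the information.
Each of these ranges then contributes separately to $L$.

The cells come from Farley's proof that $V$ has the Haagerup property \cite{Farley}.
The use of hypercontractivity to bound influences is due to Kahn, Kalai and Linial \cite{KKL}, and charging a cost separately at many scales is a familiar idea in lower bounds for data structures \cite{Wilber,PD}.
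Localising supports by commutators is classical (see \cite{BrinSquier}).
The metric effect of having two independent slopes was studied by Wladis \cite{Wladis}, who showed that $F$ is distorted in Stein's groups.

We do not answer Question \ref{Q} for every coherent group in the second family.
Our method also says nothing about Bieri--Strebel groups on a compact interval with cyclic slope group, such as Cleary's golden ratio group, which does not embed in $F$ by \cite{HydeMoore}.

\section{Preliminaries}

Groups act on the left, and maps are composed from right to left.
We write $|g|$ for word length, $\dist(g,h)=|g^{-1}h|$ and $[g,h]=ghg^{-1}h^{-1}$.
Logarithms are to base $2$.
The \emph{support} $\supp(g)$ is the set of points moved by $g$.
For any two permutations one checks directly that
\begin{equation}\label{suppcomm}
\supp([g,h])\subseteq U\cup g(U)\cup h(U),\qquad\text{where } U=\supp(g)\cap\supp(h).
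\end{equation}

\subsection{The groups}

\begin{example}\label{exV}
(Thompson's groups) Let $\Cantor=\{0,1\}^{\mathbf N}$.
For a finite binary word $u$, let $\iota_u:\Cantor\to\Cantor$ be the map $\xi\mapsto u\xi$.
The group $V$ consists of the homeomorphisms $g$ of $\Cantor$ such that, for all sufficiently long $u$, the map $g\iota_u$ is of the form $\iota_v$.
It is finitely generated and contains $F$ and $T$; see \cite{CFP}.

Fix $z_0,z_1\in V$ with $z_e(0\xi)=0e\xi$, and let $\sigma\in V$ exchange the prefixes $00$ and $01$.
For a word $w=e_1\cdots e_n$ put $z_w=z_{e_1}\cdots z_{e_n}$, so that $z_w(0\xi)=0w\xi$.
Then $\sigma_w=z_w\sigma z_w^{-1}$ exchanges the prefixes $0w0$ and $0w1$.
For fixed $n$ the elements $\sigma_w$ have disjoint supports.
\end{example}

\begin{example}
(Brin--Thompson groups) The group $2V$ of \cite{Brin} acts on $\Cantor\times \Cantor$.
It contains $V$, acting on the first coordinate, and the baker's map $(e\xi,\xi')\mapsto(\xi,e\xi')$, $e\in\{0,1\}$.
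It is a subgroup of $nV$ for every $n\geq2$.
\end{example}

\begin{example}
(Bieri--Strebel and Brown--Stein--Thompson groups)
Let $I$ be a nondegenerate closed interval, possibly unbounded, let $P<\R_+^*$ be nontrivial, and let $A\subseteq\R$ be a nonzero $\Z[P]$-submodule.
The group $G(I;A,P)$ consists of the piecewise linear homeomorphisms of $\R$ that are supported in $I$, preserve $A$, have slopes in $P$, and have finitely many breakpoints, all in $A$.
We put
$$F(n_1,\dots,n_r)=G\big([0,1];\Z[\tfrac1{n_1\cdots n_r}],\langle n_1,\dots,n_r\rangle\big).$$
These groups are finitely presented \cite{Stein}.
\end{example}

Let $A_0$ be the subgroup of $A$ generated by the numbers $(\nu-1)a$ with $\nu\in P$, $a\in A$.
Both $A$ and $A_0$ are dense in $\R$.
We shall use the following result.

\begin{thm}\label{BSthm}
\textup{(Bieri--Strebel \cite[Theorem A4.1]{BieriStrebel})}
Let $a<b$ and $a'<b'$ be points of $A$ with $(b-a)-(b'-a')\in A_0$.
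Then there is a piecewise linear homeomorphism $[a,b]\to[a',b']$ with slopes in $P$ and finitely many breakpoints, all in $A$.
\end{thm}

\begin{example}\label{exLM}
(Piecewise projective groups)
For a subring $A<\R$, Monod's group $H(A)$ consists of the homeomorphisms of $\R$ that are piecewise in $PSL_2(A)$, with finitely many breakpoints, each fixed by a hyperbolic element of $PSL_2(A)$.
The Lodha--Moore group is generated by $a(t)=t+1$ and two homeomorphisms $b,c$.
The map $b$ equals
$$t,\qquad \frac{t}{1-t},\qquad 3-\frac1t,\qquad t+1$$
on $(-\infty,0]$, $[0,\frac12]$, $[\frac12,1]$, $[1,\infty)$ respectively.
The map $c$ equals $\frac{2t}{1+t}$ on $[0,1]$ and is the identity elsewhere.
\end{example}

\begin{example}
(Broken Baumslag--Solitar groups \cite{BLT}) The group $G_\lambda$ is generated by $t\mapsto t+1$ and the two homeomorphisms that equal $t\mapsto\lambda t$ on one side of $0$ and the identity on the other.
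\end{example}

\subsection{Three classical facts}

Let $\Omega$ be a finite set, and give the set $2^\Omega$ of its subsets the uniform probability measure.
Every $f:2^\Omega\to\R$ has an expansion $f=\sum_{Y\subseteq\Omega}\hat f(Y)\chi_Y$ in the orthonormal basis $\chi_Y(S)=(-1)^{|Y\cap S|}$.

\begin{thm}\label{Bonami}
\textup{(Bonami's inequality; see \cite[Chapter 9]{ODonnell})}
For every $f:2^\Omega\to\R$,
$$\sum_Y 3^{-|Y|}\hat f(Y)^2\leq \big(\E|f|^{4/3}\big)^{3/2}.$$
\end{thm}

\begin{thm}\label{LW}
\textup{(Loomis--Whitney \cite{LoomisWhitney})}
Let $Y\subseteq[k]^d$ be nonempty, and let $N_j(Y)$ be the number of lines in direction $j$ that meet $Y$.
Then $\prod_{j=1}^dN_j(Y)\geq|Y|^{d-1}$.
\end{thm}

A set of binary words is \emph{prefix free} if none of them is a prefix of another.

\begin{thm}\label{Shannon}
\textup{(Kraft, Shannon; see \cite[Chapter 5]{CoverThomas})}
\begin{enumerate}
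\item If finitely many numbers $q_i\in(0,1)$ have sum at most $1$, then there is a prefix free family of distinct words of lengths $\lceil\log(1/q_i)\rceil$.
\item If a random word takes values in a finite prefix free set, and takes each value with probability at most $q$, then its expected length is at least $\log(1/q)$.
\end{enumerate}
\end{thm}

\section{Cells}

In this section we attach to each element of $V$ a finite directed graph.
The properties collected in Proposition \ref{cells} are all that we shall use about $V$ in the proof of Theorem \ref{obstruction}.

A \emph{cell} is a map $\Cantor\to\Cantor$ of the form $g\iota_u$, where $g\in V$ and $u$ is a finite word.
It is \emph{standard} if it equals $\iota_v$ for some $v$.
The \emph{halves} of a cell $c$ are the cells $c\iota_0$ and $c\iota_1$.
We assign to each cell one of four \emph{types}, and a list of at most two \emph{successors}:
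\begin{enumerate}
\item A nonstandard cell has type $*$, and its successors are its two halves, in order.
\item For $e\in\{0,1\}$, the cell $\iota_{ve}$ has type $e$, and its only successor is $\iota_v$.
\item The cell $\iota_\emptyset$ has type $\emptyset$ and no successors.
\end{enumerate}
A cell is determined by its type and its list of successors.
The successor relation has no cycles.
Indeed, a successor of a nonstandard cell has a strictly smaller image, and a successor of a standard cell is standard and has a strictly larger image.

For $g\in V$ let $\Cells(g)$ be the set of all cells $g\iota_u$.
Distinct words $u$ give distinct cells, since the images differ.
The set $\Cells(g)$ is closed under taking halves, and $\Cells(1)$ is the set of standard cells.
Define
$$W(g)=\big(\Cells(g)\setminus\Cells(1)\big)\ \cup\ \{\iota_\emptyset\}\ \cup\ \{\iota_{ve}\mid \iota_v\notin\Cells(g),\ e\in\{0,1\}\}.$$
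Informally, $W(g)$ is the reduced tree pair diagram of $g$, with the edges directed down the domain tree and up the range tree.

\begin{prop}\label{cells}
There is a constant $C_0$ such that the following holds for all $g,h\in V$.
\begin{enumerate}
\item $W(1)=\{\iota_\emptyset\}$ and $|W(g)\triangle W(h)|\leq C_0\dist(g,h)$. In particular $W(g)$ is finite.
\item $W(g)$ contains the cell $g$, and it contains the successors of each of its elements.
\item Any cell is a successor of at most three elements of $W(g)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For $s\in V$ the set $\Cells(s)\setminus\Cells(1)$ is finite by the definition of $V$.
So is $\Cells(1)\setminus\Cells(s)=s(\Cells(s^{-1})\setminus\Cells(1))$.
Since $\Cells(g)\triangle\Cells(gs)=g(\Cells(1)\triangle\Cells(s))$, multiplying by a generator changes $\Cells(g)$ by a bounded number of cells.
It remains to note that $|W(g)\triangle W(h)|\leq 2|\Cells(g)\triangle\Cells(h)|$, by the definition of $W$.

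(2) The cell $g=g\iota_\emptyset$ is surjective, so it is either nonstandard or equal to $\iota_\emptyset$.
In both cases it lies in $W(g)$.

Let $g\iota_u$ be nonstandard, and consider a half $g\iota_{ue}$.
If this half is nonstandard, it lies in $W(g)$.
Otherwise, not being surjective, it equals $\iota_{ve'}$ for some word $v$ and letter $e'$.
If we had $\iota_v=g\iota_{u'}$, then $u'e'=ue$, and so $g\iota_u=\iota_v$ would be standard.
Hence $\iota_v\notin\Cells(g)$, and the half lies in $W(g)$.

Now let $\iota_{ve}\in W(g)$, so that $\iota_v\notin\Cells(g)$.
If $v$ is empty then $\iota_v\in W(g)$.
If $v=v'e'$, then $\iota_{v'}\notin\Cells(g)$ because $\Cells(g)$ is closed under taking halves, and again $\iota_v\in W(g)$.

(3) A cell is a half of at most one element of $\Cells(g)$, and it is the successor of at most two standard cells.
\end{proof}

\section{Grids in groups that map regularly to $V$}

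This section contains the proof of Theorem \ref{obstruction}.
We begin with an isoperimetric inequality, which says that an unlikely event is sensitive to many lines.
Let $\Omega=[k]^d$, and let $S$ be a uniformly random subset of $\Omega$.
For a line $\Lambda$, let $S^\Lambda$ be obtained from $S$ by replacing $S\cap\Lambda$ with an independent uniformly random subset of $\Lambda$.

\begin{lem}\label{isoperimetry}
Let $f:2^\Omega\to\{0,1\}$ have mean $p=2^{-h}$, where $h\geq10$. Then
$$\frac1d\sum_\Lambda\Prob\big(f(S)\neq f(S^\Lambda)\big)\ \geq\ \frac p8\min(h,2^d),$$
the sum being over all lines.
\end{lem}

\begin{proof}
We have $\E f(S)f(S^\Lambda)=\sum_{Y\cap\Lambda=\emptyset}\hat f(Y)^2$, and so
$$\Prob\big(f(S)\neq f(S^\Lambda)\big)=\E\big(f(S)-f(S^\Lambda)\big)^2=2\sum_{Y\cap\Lambda\neq\emptyset}\hat f(Y)^2.$$
By Theorem \ref{LW} and the inequality of arithmetic and geometric means, every nonempty $Y$ satisfies
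$$\frac1d\sum_{j}N_j(Y)\geq|Y|^{1-1/d}\geq\frac12\min(|Y|,2^d).$$
The left side in the statement is therefore at least $\sum_Y\hat f(Y)^2\min(|Y|,2^d)$.

By Theorem \ref{Bonami},
$$\sum_{|Y|\leq h/4}\hat f(Y)^2\leq 3^{h/4}p^{3/2}=p\Big(\frac34\Big)^{h/4}\leq\frac p2,$$
since $(3/4)^{5/2}<1/2$.
As $\sum_Y\hat f(Y)^2=p$, the sets with $|Y|>h/4$ carry weight at least $p/2$.
The lemma follows.
\end{proof}

We now fix notation for the rest of the section.
Let $\Theta:H\to V$ be a regular map whose fibres have at most $\kappa$ elements.
After composing with a left translation we may assume that $\Theta(1)=1$.
Let $(b_w)_{w\in\Omega}$ be a $(d,k,L)$-grid in $H$ with $L\geq2$ and $2\leq k\leq2^d$.
Put
$$N=k^d,\qquad W(S)=W(\Theta(b_S)).$$
If $S\triangle S'$ is contained in a line, then $b_S^{-1}b_{S'}=b_{S\setminus S'}^{-1}b_{S'\setminus S}$ has length at most $2Lk$.
By Proposition \ref{cells}, in that case
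\begin{equation}\label{lip}
|W(S)\triangle W(S')|\leq C_1Lk,
\end{equation}
where $C_1\geq1$ depends only on $\Theta$.
Since $\Omega$ is a union of $N/k$ lines, every $W(S)$ has at most $M=1+\lceil C_1LN\rceil$ elements.

From now on we consider only the finitely many cells that lie in some $W(S)$.
For such a cell $c$ put
$$p_c=\Prob(c\in W(S)),\qquad h_c=\log(1/p_c).$$
Note that $\sum_cp_c\leq M$.
Finally, put $K=8C_1L$ and $R=16K$.

\begin{lem}\label{upper}
$\displaystyle\sum_{c\,:\,h_c\geq10}p_c\min(h_c,2^d)\leq KN.$
\end{lem}

\begin{proof}
Apply Lemma \ref{isoperimetry} to the indicator function of the event $c\in W(S)$, and sum over the cells with $h_c\geq10$.
There are $dN/k$ lines, so by \eqref{lip} the sum of the left sides is at most
$$\frac1d\sum_\Lambda\E|W(S)\triangle W(S^\Lambda)|\leq\frac Nk\,C_1Lk=\frac{KN}8.\qedhere$$
\end{proof}

The next lemma shows that every range of values of $h_c$ makes a contribution of order $N$ to this sum.

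\begin{lem}\label{lower}
There is a $d_0$, depending only on $C_1$ and $\kappa$, with the following property.
If $d\geq d_0$, $L\leq d$ and $d^4\leq t\leq2^d$, then
$$\sum_{c\,:\,t/R<h_c\leq t}p_ch_c\ \geq\ \frac N8.$$
\end{lem}

\begin{proof}
Call a cell \emph{rare} if $h_c>t$, and \emph{common} otherwise.
Let $n(S)$ be the number of rare cells in $W(S)$.
We may assume that $t\geq10$, so Lemma \ref{upper} gives
\begin{equation}\label{fewrare}
\E\,n(S)\leq KN/t.
\end{equation}
We shall describe $\Theta(b_S)$ by a binary word, and compare the expected length of that word with $N$.

Put $m=\lceil\log(M+1)\rceil$, so that every integer between $0$ and $M$ can be written with exactly $m$ bits.
Apply Theorem \ref{Shannon}(1) to the numbers $p_c/M$.
This assigns \emph{names} to the cells, forming a prefix free family that does not depend on $S$, such that the name of $c$ has length at most $h_c+m+1$.

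Given $S$, number the rare cells of $W(S)$ from $1$ to $n=n(S)$, using some fixed order on cells.
A \emph{reference} to a cell $c\in W(S)$ consists of one bit saying whether $c$ is rare, followed by its number if it is rare and by its name if it is common.
The \emph{description} of $S$ is the concatenation of:
\begin{enumerate}
\item The integer $n$, written with $m$ bits.
\item A reference to the cell $\Theta(b_S)$.
\item For each rare cell of $W(S)$ in turn, two bits giving its type, followed by references to its successors.
\end{enumerate}
This makes sense by Proposition \ref{cells}(2).

A description can be parsed from left to right, and one can tell where it ends.
Hence the set of descriptions is prefix free.
A cell is determined by its type and successors, and the successor relation has no cycles.
So by induction the description determines every rare cell of $W(S)$, and therefore it determines $\Theta(b_S)$.
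The elements $b_S$ are distinct, so at most $\kappa$ of the $2^N$ sets $S$ have a given description.
By Theorem \ref{Shannon}(2), the expected length of the description is at least $N-\log\kappa$.

We next bound the length from above.
There are at most $2n+1$ references.
Each has length at most $m+2$, plus $h_c$ if it refers to a common cell $c$.
The references with $h_c\leq t/R$ contribute at most $(2n+1)t/R$ to these extra terms.
By Proposition \ref{cells}(3), no cell is referred to more than four times.
So the length is at most
$$(n+1)(2m+6)+\frac{(2n+1)t}R+4\sum_{\substack{c\in W(S)\\ t/R<h_c\leq t}}h_c.$$
Taking expectations and using \eqref{fewrare}, we obtain
$$N-\log\kappa\leq\Big(\frac{KN}t+1\Big)(2m+6)+\frac{2KN+t}R+4\sum_{t/R<h_c\leq t}p_ch_c.$$

Since $t\leq2^d\leq N$ and $R=16K$, the middle term on the right is at most $N/4$.
Since $\log N\leq d^2$ and $L\leq d$, we have $m\leq2d^2$ for large $d$.
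Moreover $K/t\leq8C_1/d^3$ and $N\geq2^d$.
So for large $d$ the first term on the right and $\log\kappa$ add up to at most $N/4$.
The last term is then at least $N/2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Since $L\log L\geq L\geq2$, we may assume that $L\leq d$ and that $d$ is as large as we please.
Let $s\geq0$ be the largest integer with $d^4R^s\leq2^d$.
Apply Lemma \ref{lower} with $t=d^4R^i$ for $i=1,\dots,s$.
The intervals $(t/R,t]$ so obtained are disjoint and contained in $[10,2^d]$.
Comparing with Lemma \ref{upper} gives $sN/8\leq KN$, that is, $s\leq8K$.
By the maximality of $s$,
$$d-4\log d<(8K+1)\log(16K).$$
As $K=8C_1L$, this proves the theorem.
\end{proof}

\begin{remark}\label{sharp}
The group $V$ contains a $(d,2^\ell,O(d))$-grid for all $d$ and $\ell$, so the bound cannot be improved beyond $d\leq CL$.
To see this, use the elements $\sigma_w$ of Example \ref{exV} with $w$ of length $d\ell$, and let the $j$-th coordinate of $w$ be the subword formed by the letters in positions congruent to $j$ modulo $d$.
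The prefixes of the words on one line form a tree with $O(d2^\ell)$ vertices.
A depth first traversal of this tree expresses any product of the corresponding $\sigma_w$ as a word of length $O(d2^\ell)$ in $z_0^{\pm1},z_1^{\pm1},\sigma$.
\end{remark}

\section{Grids in groups of homeomorphisms}

The model for the construction in this section is a solvable group.

\begin{example}\label{solvable}
Let $BS(1,2)=\langle y\mapsto y+1,\ y\mapsto2y\rangle$ act on $\Z[\frac12]$, and let $H$ be the permutational wreath product $\big(\bigoplus_{\Z[1/2]}\Z/2\big)\rtimes BS(1,2)$.
Take $\ell=\lceil\log d\rceil$ and $k=2^\ell$.
Identify $[k]^d$ with the integers $0\leq w<k^d$ written in base $k$, and let $b_w$ be the lamp at $w$.
A line has the form $\{s+k^{j}x\mid0\leq x<k\}$.
A product of lamps on this line is the conjugate, by $y\mapsto s+k^jy$, of a product of lamps at points $0\leq x<k$.
Translation by a nonnegative integer less than $2^n$ has length $O(n)$, so the product has length $O(d\ell+k\ell)$.
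Thus $H$ has $(d,k,O(\log d))$-grids, and $H\in\NN$ by Theorem \ref{obstruction}.
\end{example}

The example works because a lamp is unchanged by dilations about its position.
Homeomorphisms with small support do not have this property, but their germs may.
We therefore build lamps as commutators that depend only on germs.

Fix $0<\lambda\leq\frac14$.
Let $g\in\Homeo^+(\R)$, $x\in\R$ and $\rho>0$.
We say that $g$ is:
\begin{enumerate}
\item \emph{right broken at $x$ with range $\rho$} if it is the identity on $(-\infty,x]$ and $g(y)=x+\lambda(y-x)$ on $[x,x+\rho]$;
\item \emph{left broken at $x$ with range $\rho$} if it is the identity on $[x,\infty)$ and $g(y)=x+\lambda(y-x)$ on $[x-\rho,x]$.
\end{enumerate}
Let $H<\Homeo^+(\R)$ be a group with a fixed finite generating set.
For $t\in\R$, let $\|t\|_+$ be the least length of an element of $H$ that agrees with $y\mapsto y+t$ on $[-1,1]$.
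For $\nu>0$, define $\|\nu\|_\times$ in the same way using $y\mapsto\nu y$.
If there is no such element, the value is $\infty$.

\begin{prop}\label{criterion}
Suppose that $\alpha,\beta\in H$ are respectively right and left broken at $0$ with range $1$.
Then there is a constant $C$ with the following property.
Let $X_1,\dots,X_d$ be sets of $k\geq2$ real numbers each, let $\nu_1,\dots,\nu_d>0$ and $L\geq1$, and assume that:
\begin{enumerate}
\item The $k^d$ sums $x_1+\dots+x_d$ with $x_j\in X_j$ are distinct.
\item $\sum_j\max_{x\in X_j}|x|\leq\lambda^4$, and $|x/\nu_j|\leq\lambda^4$ for all $j$ and all $x\in X_j$.
\item For all $j$ and all $x\in X_j$,
$$\|x\|_+\leq k/d,\qquad\|\nu_j\|_\times\leq k,\qquad\|x/\nu_j\|_+\leq L.$$
\end{enumerate}
Then $H$ contains a $(d,k,CL)$-grid.
\end{prop}

No lower bound is assumed on the gaps between the sums.
None is needed, because the smallest gap is itself the displacement of a short translation.
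The lamps are supplied by the following lemma.

\begin{lem}\label{commutator}
Let $g$ be right broken at $x$ and let $h$ be left broken at $x+\epsilon$, both with range $\epsilon/\lambda$.
Then:
\begin{enumerate}
\item $[g,h]$ is supported in $[x,x+\epsilon]$, and depends only on $x$, $\epsilon$ and $\lambda$.
\item $[g,h]$ is right broken at $x$ and $[g,h]^{-1}$ is left broken at $x+\epsilon$, both with range $\epsilon/2$.
In particular $[g,h]\neq1$.
\end{enumerate}
\end{lem}

\begin{proof}
We may take $x=0$.
The intersection of the supports of $g$ and $h$ lies in $(0,\epsilon)$, and both maps send this interval into itself.
By \eqref{suppcomm}, $[g,h]$ is supported in $[0,\epsilon]$.
The hypotheses determine $g$ on $(-\infty,\epsilon/\lambda]$ and $h$ on $[\epsilon-\epsilon/\lambda,\infty)$.
For $y\in[0,\epsilon]$ we find in turn that
$$h^{-1}(y)\in[\epsilon-\epsilon/\lambda,\epsilon],\qquad g^{-1}h^{-1}(y)\in[\epsilon-\epsilon/\lambda,\epsilon/\lambda],\qquad hg^{-1}h^{-1}(y)\in[0,\epsilon/\lambda].$$
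So the computation of $[g,h](y)$ uses only values of $g$ and $h$ that are determined.
This proves (1).

If $0\leq y\leq(1-\lambda)\epsilon$, then $h^{-1}(y)\leq0$ is fixed by $g$, and so $[g,h](y)=g(y)$.
This proves the first assertion of (2).
The second follows by reflection, since $[g,h]^{-1}=[h,g]$.
\end{proof}

We write $b(x,\epsilon)$ for the homeomorphism $[g,h]$ of the lemma.

\begin{proof}[Proof of Proposition \ref{criterion}]
Throughout, constants depend only on $|\alpha|$ and $|\beta|$.
The element $z=\alpha\beta$ agrees with $y\mapsto\lambda y$ on $[-1,1]$.
We also use the following observation.
If some elements act on $[-1,1]$ as translations, then any product of them and their inverses, in which the absolute values of the displacements add up to at most $\frac12$, acts on $[-\frac12,\frac12]$ as a translation.

Identify $[k]^d$ with $X_1\times\dots\times X_d$, and let $p(w)$ be the sum of the coordinates of $w$.
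Let $\gamma$ be the least distance between two of the points $p(w)$, and let $\gamma_j$ be the least distance between two points of $X_j$.
Then $|p(w)|\leq\lambda^4$ and $0<\gamma\leq\gamma_j\leq2\lambda^4$.
Put
$$\epsilon=\lambda^3\gamma,\qquad b_w=b(p(w),\epsilon).$$
The $b_w$ are nontrivial and have disjoint supports.
So they commute, and the products $b_S$ are distinct.
We must show that if $S$ lies in a line, then $b_S\in H$ and $|b_S|=O(Lk)$.

Since $\gamma$ is a difference of two sums, some element of length at most $2k$ is the translation by $\gamma$ on $[-\frac12,\frac12]$.
Conjugating it by $z^3$ gives an element $\zeta$ of length $O(k)$ that is the translation by $\epsilon$ on $[-\lambda^3/2,\lambda^3/2]$.

\medskip
{\bf Step 1}: \emph{Small bumps.}
Fix a direction $j$, and put $\delta=\gamma_j/\nu_j\leq2\lambda^4$.
This is a difference of two numbers $x/\nu_j$ with $x\in X_j$.
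So some $\tau\in H$ of length at most $2L$ is the translation by $\delta$ on $[-\frac12,\frac12]$.
Then $\tau\beta\tau^{-1}$ is left broken at $\delta$ with range $\frac12\geq\delta/\lambda$.
Hence $u=[\alpha,\tau\beta\tau^{-1}]$ equals $b(0,\delta)$.
Put
$$\alpha_j=zuz^{-1},\qquad\beta_j=z\tau^{-1}u^{-1}\tau z^{-1}.$$
These elements have length $O(L)$ and are supported in $[0,\lambda\delta]$ and $[-\lambda\delta,0]$ respectively.
By Lemma \ref{commutator}, they are respectively right and left broken at $0$ with range $\lambda\delta/2$.

\medskip
{\bf Step 2}: \emph{Rows of bumps.}
Consider a line in direction $j$, and let $s$ be the sum of its fixed coordinates.
Its points are indexed by $x\in X_j$, and the corresponding values of $p$ are $s+x$.
Choose:
\begin{enumerate}
\item $\theta$ of length at most $k$, equal to the translation by $s$ on $[-\frac12,\frac12]$;
\item $D$ of length at most $k$, equal to $y\mapsto\nu_jy$ on $[-1,1]$;
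\item for each $x\in X_j$, an element $\tau_x$ of length at most $L$, equal to the translation by $x/\nu_j$ on $[-1,1]$.
\end{enumerate}
On $[-\lambda\delta,\lambda\delta]$ the element $g_x=\theta D\tau_x$ is the map $y\mapsto s+x+\nu_jy$.
The image of this interval is $s+x+[-\lambda\gamma_j,\lambda\gamma_j]$.
It lies in $[-\frac32\lambda^4,\frac32\lambda^4]$, where $\zeta$ is the translation by $\epsilon$.
Put
$$A_x=g_x\alpha_jg_x^{-1},\qquad B_x=\zeta g_x\beta_jg_x^{-1}\zeta^{-1}.$$
Then $A_x$ is right broken at $s+x$ and $B_x$ is left broken at $s+x+\epsilon$.
Both have range $\lambda\gamma_j/2\geq\epsilon/\lambda$.
By Lemma \ref{commutator},
$$[A_x,B_x]=b(s+x,\epsilon).$$
Moreover, $A_x$ and $B_x$ are supported in $s+x+[-\gamma_j/4,\gamma_j/4]$, and these intervals are disjoint for distinct $x\in X_j$.

\medskip
{\bf Step 3}: \emph{One commutator.}
Let $S$ be a subset of the line, viewed as a subset of $X_j$.
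By the disjointness just noted,
$$b_S=\Big[\prod_{x\in S}A_x,\ \prod_{x\in S}B_x\Big].$$
The elements $\theta$, $D$ and $\zeta$ do not depend on $x$, so
\begin{align*}
\prod_{x\in S}A_x&=(\theta D)\Big(\prod_{x\in S}\tau_x\alpha_j\tau_x^{-1}\Big)(\theta D)^{-1},\\
\prod_{x\in S}B_x&=(\zeta\theta D)\Big(\prod_{x\in S}\tau_x\beta_j\tau_x^{-1}\Big)(\zeta\theta D)^{-1}.
\end{align*}
Both have length $O(Lk)$, and hence so does $b_S$.
\end{proof}

When there are two independent slopes, the sets $X_j$ will be built from the following sequence.
It is bounded in the real absolute value, but grows geometrically in another one.

\begin{lem}\label{digits}
Let $p,q>1$ be multiplicatively independent real numbers.
There is a sequence $\omega_0=1,\omega_1,\omega_2,\dots$ in $\langle p,q\rangle\cap[1,p)$ such that:
\begin{enumerate}
\item The ratios $\omega_{r+1}/\omega_r$ take at most two values.
\item The sums $\sum_{r\in E}\omega_r$, over finite sets $E$ of indices, are distinct.
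\end{enumerate}
\end{lem}

\begin{proof}
The number $\eta=\log q/\log p$ is irrational.
We claim that the field $\Q(p,q)$ has an absolute value $|\cdot|_v$ for which
$$\Delta=\log|q|_v-\eta\log|p|_v\neq0.$$
Suppose first that one of $p,q$ is transcendental, or is algebraic but not a unit.
Then some discrete valuation of $\Q(p,q)$ is nonzero on $p$ or on $q$.
Its values are integers and $\eta$ is irrational, so the associated absolute value has $\Delta\neq0$.
Otherwise $p$ and $q$ are units in a number field.
The logarithmic embedding of the unit group has finite kernel and discrete image, so it sends $p$ and $q$ to linearly independent vectors.
Hence $\Delta\neq0$ for some archimedean absolute value.
This proves the claim.

For an integer $a$ put $\omega_r=q^{ar}p^{-\lfloor ar\eta\rfloor}$.
These numbers lie in $[1,p)$ and satisfy (1).
The difference between $\log|\omega_r|_v$ and $ar\Delta$ is bounded independently of $a$ and $r$.
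So we can choose $a$ such that $|\omega_{r+1}|_v\geq3|\omega_r|_v$ for all $r$.
In any nontrivial combination of the $\omega_r$ with coefficients $0,\pm1$, the last nonzero term is then larger for $|\cdot|_v$ than all the others together.
This gives (2).
\end{proof}

\section{Proof of the main theorems}

In each of the three theorems we find a finitely generated subgroup that, for all large $d$, has a $(d,k,L)$-grid with $k$ polynomial in $d$ and $L$ polynomial in $\log d$.
By Theorem \ref{obstruction}, such a subgroup has no regular map to $V$.
Implied constants are independent of $d$.

\begin{proof}[Proof of Theorem \ref{main1}]
We may assume that $x=0$.
After replacing $\alpha$ and $\beta$ by suitable powers, they are right and left broken at $0$ for a common ratio $\lambda\leq\frac14$.
Choose multiplicatively independent $p,q>1$ in the group of hypothesis (1), and let $(\omega_r)$ be given by Lemma \ref{digits}.
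For each of the at most two ratios $\omega_{r+1}/\omega_r$, choose an element of $G$ that is multiplication by this ratio near $0$.
After rescaling the coordinate, we may assume that these elements are linear on $[-6p^3,6p^3]$, that this interval lies in $J$, and that $\alpha,\beta$ have range $1$.
Choose $\tau\in G$ that is the translation by some $c\in(0,1/p]$ on this interval.
Let $H$ be generated by these at most five elements.

For $r'\leq r$, let $D_{r',r}$ be the element obtained by applying in turn the generators with ratios $\omega_{r'+1}/\omega_{r'},\dots,\omega_r/\omega_{r-1}$.
It has length at most $r-r'$.
All quotients $\omega_i/\omega_{r'}$ lie in $(1/p,p)$, so $D_{r',r}$ is multiplication by $\omega_r/\omega_{r'}$ on $[-6p^2,6p^2]$.
Consequently:
\begin{itemize}
\item[$(*)$] If $g$ is the translation by $t$ on $[-\rho,\rho]$, where $\rho+|t|\leq6p^2$, then $D_{r',r}\,g\,D_{r',r}^{-1}$ is the translation by $t\omega_r/\omega_{r'}$ on $[-\rho/p,\rho/p]$.
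\end{itemize}
Applying this to $\tau$ with $\rho=3p^2$, we obtain for each $r$ an element of length $O(r+1)$ that is the translation by $c\omega_r$ on $[-3p,3p]$.

Let $d$ be large, and put $\ell=\lceil3\log d\rceil$ and $k=2^\ell$.

\medskip
{\bf Claim}: There is a number $0<c'\leq\ell/(k-1)$ and an element of $H$ of length $O(\ell^2)$ that is the translation by $c'$ on $[-2p,2p]$.

\medskip
{\bf Proof}: The $k$ subset sums of $\omega_1,\dots,\omega_\ell$ are distinct and lie in $[0,\ell p]$.
So two of them differ by a number $e$ with $0<e\leq\ell p/(k-1)\leq p$.
This number is a sum of at most $\ell$ terms $\pm\omega_r$ with $r\leq\ell$.
Order the terms as follows.
As long as both signs are available, take a positive term if the partial sum is at most $0$, and a negative term otherwise.
Then take the remaining terms.
All partial sums lie in $[-p,p]$, and $cp\leq1$.
So when the corresponding translations by $\pm c\omega_r$ are applied in this order to a point of $[-2p,2p]$, the point stays in $[-3p,3p]$.
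Their product is the required element, with $c'=ce$.

\medskip
By the claim and $(*)$, for $r'\leq r$ the translation by $c'\omega_r/\omega_{r'}$ on $[-2,2]$ is realised by an element of length $O(\ell^2+r-r')$.
For $1\leq j\leq d$ put
$$\nu_j=\omega_{(j-1)\ell},\qquad X_j=\Big\{c'\sum_{r\in E}\omega_r\ \Big|\ E\subseteq\{(j-1)\ell+1,\dots,j\ell\}\Big\}.$$
We check the hypotheses of Proposition \ref{criterion}.
The first holds by Lemma \ref{digits}.
The quantities in the second are at most $c'd\ell p\leq pd\ell^2/(d^3-1)$, which is less than $\lambda^4$ for large $d$.
Finally, for $x\in X_j$ each of $x$ and $x/\nu_j$ is a sum of at most $\ell$ of the displacements just obtained, with total at most $1$.
Hence
$$\|x\|_+=O(d\ell^3),\qquad\|\nu_j\|_\times\leq d\ell,\qquad\|x/\nu_j\|_+=O(\ell^3).$$
Since $k\geq d^3$, the third hypothesis holds for large $d$ with $L=O(\ell^3)$.
So $H$ has a $(d,k,O(\log^3d))$-grid for all large $d$.
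\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Choose $a<x<b$ in $A\cap I$.
Let $\phi(y)=x+\nu(y-x)+t$, where $\nu\in P$ and $t\in A_0$.
Then $\phi(y)-y\in A_0$ for all $y\in A$.
Suppose that $J$ is an interval with endpoints in $A$, and that $J$ and $\phi(J)$ lie in $(a,b)$.
Applying Theorem \ref{BSthm} on each side of $J$, we can extend $\phi|_J$ to an element of $G(I;A,P)$ supported in $[a,b]$.

Taking $t=0$ and $J$ a small neighbourhood of $x$ gives hypothesis (1) of Theorem \ref{main1}.
Replacing such an element by the identity on one side of $x$ gives (2).
Taking $\nu=1$ gives (3), since $A_0$ is dense.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are clear.
The slope group is free abelian of finite rank, so $(3)\Rightarrow(4)$ follows from Corollary \ref{cor1}.
If the slope group is cyclic, then its generator $m>1$ is a rational number with an integral power, and hence an integer.
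In that case $G$ is the group $F(m)$, which embeds in $F$ \cite{BCS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The element $f_0f_1^{-1}$ is the translation by $\mu-1$ on $[1,\infty)$.
So for $r\geq1$ the element
$$\tau_r=f_0^{-r}(f_0f_1^{-1})f_0^r,$$
of length $O(r)$, is the translation by $(\mu-1)\mu^{-r}$ on $[\mu^{-r},\infty)$.
Since $\tau_2$ maps $[\mu^{-2},\infty)$ onto $[\mu^{-1},\infty)$, the conjugate $\tau_2^{-1}\tau_1\tau_2$ is the translation by $1-\mu^{-1}$ on $[\mu^{-2},\infty)$.
Hence $z=\tau_2^{-1}\tau_1\tau_2f_0^{-1}$ satisfies
$$z(y)=1+(y-1)/\mu\qquad\text{for }y\geq\mu^{-1}.$$

Choose an integer $s$ with $\lambda=\mu^{-s}\leq\frac14$.
Then $\alpha=f_1^{-s}$ and $\beta=(zf_1)^s$ are right and left broken at $1$ with range $1-\mu^{-1}$.
Change to the affine coordinate in which $\mu^{-1}$ becomes $-1$ and $1$ becomes $0$.
Now $\alpha$ and $\beta$ are broken at $0$ with range $1$.
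On the half line $[-1,\infty)$, the element $z^{sr}$ is multiplication by $\lambda^r$, and $\tau_{sr+1}$ is the translation by $\lambda^r$.

Let $d$ be large, and put $\ell=\lceil3\log d\rceil$, $k=2^\ell$ and
$$\nu_j=\lambda^{(j-1)\ell},\qquad X_j=\Big\{\nu_j\sum_{r\in E}\lambda^{4+r}\ \Big|\ E\subseteq\{1,\dots,\ell\}\Big\}.$$
The first two hypotheses of Proposition \ref{criterion} hold because $\lambda\leq\frac14$.
For $x\in X_j$ we have
$$\|x\|_+=O(d\ell^2),\qquad\|\nu_j\|_\times=O(d\ell),\qquad\|x/\nu_j\|_+=O(\ell^2).$$
So $B_\mu$ has a $(d,k,O(\log^2d))$-grid for all large $d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
We exhibit a copy of some $B_\mu$ in each group.

(1) Use the notation of Example \ref{exLM}, and the coordinate $y=t/(1-t)$, which identifies $[0,1)$ with $[0,\infty)$.
In this coordinate $c$ is $y\mapsto2y$.
On $[0,1)$ the element $\phi=b^{-1}a$ is $t\mapsto1/(2-t)$, which is $y\mapsto y+1$.
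So $c$ and $\phi c\phi^{-1}$ are supported in $[0,1)$, and they act there as the generators $f_0$ and $f_1$ of $B_2$.

(2) Choose a unit $u\in A$ with $\mu=u^2>1$.
The maps $y\mapsto\mu y$ and $y\mapsto1+\mu(y-1)$ are hyperbolic elements of $PSL_2(A)$, and they fix $0$ and $1$ respectively.
So $f_0,f_1\in H(A)$.

(3) Put $\mu=\max(\lambda,\lambda^{-1})$.
Then $f_0$ is a generator of $G_\lambda$ or the inverse of one, and $f_1$ is its conjugate by $t\mapsto t+1$.

(4) After a reflection we may assume that $I$ is unbounded above.
Choose $\mu>1$ in $P$ and $p<p'$ in $A\cap I$.
Then $f_p,f_{p'}\in G(I;A,P)$, and they generate an affine conjugate of $B_\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $H<2V$ be generated by $V$ and the baker's map $\phi$.
Let $\pi\in V$ exchange the first two letters of a sequence.
Then $\phi^{-i}\pi\phi^i$ exchanges the letters in positions $i+1$ and $i+2$ of the first coordinate.
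So any permutation of the letters in positions $2,\dots,m+1$ is realised by an element of length $O(m^3)$.

Let $d$ be large, and put $\ell=\lceil4\log d\rceil$, $k=2^\ell$ and $m=d\ell$.
Identify $[k]^d$ with the binary words of length $m$, cut into $d$ consecutive blocks of length $\ell$.
Put $b_w=\sigma_w$, as in Example \ref{exV}.
A subset of a line in the last direction has the form $\{ux\mid x\in S\}$, where $S\subseteq\{0,1\}^\ell$.
The corresponding product is
$$z_u\Big(\prod_{x\in S}\sigma_x\Big)z_u^{-1},$$
which has length $O(m+k\ell)$.
Conjugation by a permutation of the letters permutes the $\sigma_w$ accordingly, and it can be used to exchange any block with the last one.
So in every direction the products have length $O(m^3+k\ell)=O(k\ell)$.
Thus $H$ has a $(d,k,O(\log d))$-grid for all large $d$.
\end{proof}

\end{document}
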